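\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{\textbf{\large Entropy dissipation and rates of convergence to Maxwellians for renormalized solutions of the Landau and non-cutoff Boltzmann equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantitative $H$-theorem for the spatially inhomogeneous Landau equation, including the Coulomb case, and for the Boltzmann equation without angular cutoff on the torus. It applies to every renormalized solution with defect measure. The data may be arbitrarily large, no regularity or pointwise bound is assumed, and the constants depend only on the mass, energy, entropy and collision kernel. Outside a fraction $O(T^{-\kappa})$ of the times in $[0,T]$, the solution truncated at height $T^\kappa$ is within $O(T^{-\kappa})$ of a global Maxwellian in $L^1$, and the solution itself is within $O(1/\log T)$. For the Landau equation we also obtain the exponent $1/4$ in mean square, after renormalization and locally in velocity. As an application, we prove algebraic decay of the relative entropy at all times for conservative solutions with nonincreasing entropy, one global $L^p$ bound and one moment of order greater than two.
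\end{abstract}

\section{Introduction}

The theory of renormalized solutions, founded by DiPerna and Lions \cite{DL}, gives global solutions of the Boltzmann equation for all data of finite mass, energy and entropy. It was extended to the Landau equation and to long-range interactions by Lions, Villani and Alexandre \cite{L1,V1,AV1,AV2}. At this level of generality, the trend to equilibrium has been studied by compactness arguments which go back to Desvillettes \cite{D2} and Lions \cite{L2}, and which give no rate. Explicit rates for large data were obtained by Desvillettes and Villani \cite{DV}, assuming uniform in time bounds on all moments and derivatives and a pointwise lower bound. See \cite{V3} for a survey of both subjects.

Let us first fix the equations and the notion of solution. On $\T^3=\R^3/\mathbb Z^3$ we consider
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f),\qquad t>0,\ x\in\T^3,\ v\in\R^3 .
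\end{equation}
We write $z=v-v_*$, $f_*=f(v_*)$, $\nabla=\nabla_v$ and $\nabla_*=\nabla_{v_*}$. The \emph{Landau operator} and its entropy dissipation are
\begin{align*}
Q(f)&=\nabla\cdot\int a(z)(f_*\nabla f-f\nabla_* f_*)\,dv_*,\qquad a(z)=|z|^\gamma(|z|^2I-z\otimes z),\\
D(f)&=2\iint|z|^\gamma\big|z\times(\nabla-\nabla_*)\sqrt{ff_*}\big|^2dv\,dv_*,
\end{align*}
where $-3\le\gamma<0$. The Coulomb case is $\gamma=-3$. For the \emph{Boltzmann operator},
\begin{align*}
Q(f)&=\iint\cB\,(f'f_*'-ff_*)\,d\sigma\,dv_*,\\
D(f)&=\frac14\iiint\cB\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma\,dv\,dv_* .
\end{align*}
Here $\sigma\in S^2$, primes denote evaluation at $v',v_*'=\frac12(v+v_*\pm|z|\sigma)$, and $\cB=|z|^\gamma\mathsf b(\theta)$, where $\theta$ is the angle between $z$ and $\sigma$. We assume that $\mathsf b$ is comparable to $\theta^{-2-2s}$ on $(0,\pi/2]$ and vanishes elsewhere, with $0<s<1$ and $-3<\gamma<2-2s$.

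Throughout the paper we put
\[
\beta(f)=\frac f{1+f},\qquad g=\beta(f).
\]
Following \cite{V1,AV1,AV2}, one defines $Q(f)/(1+f)^2$ as the sum of a distribution $\cR$ and a nonnegative function $\cP$. In the Landau case, with $\bar a=a*f$, $\bar b=\nabla\cdot\bar a$ and $\bar c=\nabla\cdot\bar b$,
\[
\langle\cR,\phi\rangle=\int\big(g\,\bar a:\nabla^2\phi+2g\,\bar b\cdot\nabla\phi+g^2\bar c\,\phi\big)dv,
\qquad \cP=\frac{2\,\bar a\nabla f\cdot\nabla f}{(1+f)^3}.
\]
In the Boltzmann case,
\begin{align*}
\langle\cR,\phi\rangle&=\iint f_*\,g\Big(\int\cB\,(\phi'-\phi)\,d\sigma\Big)dv\,dv_*-C_{\mathsf b}\int g^2\,(|\cdot|^\gamma*f)\,\phi\,dv,\\
\cP&=\iint\cB\,f_*'\,\frac{(f'-f)^2}{(1+f)^2(1+f')}\,d\sigma\,dv_* .
\end{align*}
The angular integral in $\cR$ is a principal value. The finite constant $C_{\mathsf b}$ comes from the cancellation lemma of \cite{ADVW}, which reads $\iint\cB(f_*'-f_*)\,d\sigma\,dv_*=C_{\mathsf b}|\cdot|^\gamma*f$.

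\begin{definition}\label{def}
A function $f\ge0$ is a renormalized solution of \eqref{eq} with bound $E_0$ if, for almost every $t$,
\begin{equation}\label{bounds}
\iint f\,dx\,dv=1,\qquad \iint f\,(|v|^2+|\log f|)\,dx\,dv\le E_0,
\end{equation}
if $\int_0^\infty\!\int_{\T^3}D(f)\,dx\,dt\le E_0$, and if $\cP\in L^1_{\rm loc}$ and
\begin{equation}\label{super}
\partial_tg+v\cdot\nabla_xg\ \ge\ \cR+\cP
\end{equation}
in the sense of distributions.
\end{definition}

The difference between the two sides of \eqref{super} is the defect measure. The solutions constructed in \cite{V1,AV1,AV2} from data of unit mass have these properties, with $E_0$ depending only on the initial energy and entropy.

Let $\cM$ be the set of global Maxwellians
\[
M(v)=\rho\,(2\pi\vartheta)^{-3/2}e^{-|v-v_0|^2/2\vartheta},\qquad\rho\ge0,\ v_0\in\R^3,\ \vartheta>0.
\]
The question studied here is whether $E_0$ alone bounds, in a quantitative way, the time which a solution needs to come close to $\cM$. The main theorem answers it affirmatively.

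\begin{theorem}\label{MT1}
There is an absolute constant $\kappa>0$ with the following property. Let $f$ be a renormalized solution of the Landau or Boltzmann equation with bound $E_0$. For every $T\ge2$ there is a set $Z_T\subset[0,T]$ with $|Z_T|\le CT^{1-\kappa}$ such that, for each $t\in[0,T]\setminus Z_T$, some $M_t\in\cM$ satisfies
\begin{equation}\label{main}
\big\|\min\{f(t),T^\kappa\}-M_t\big\|_{L^1(\T^3\times\R^3)}\le CT^{-\kappa}.
\end{equation}
The parameters of $M_t$ satisfy $\rho,\vartheta\in[1/C,C]$ and $|v_0|\le C$. The constant $C$ depends only on $E_0$ and on the collision kernel.
\end{theorem}

The entropy bound controls the mass removed by the truncation, and we obtain

\begin{corollary}\label{Cor}
Under the same assumptions, for all $T\ge2$,
\[
\frac1T\int_0^T\inf_{M\in\cM}\|f(t)-M\|_{L^1(\T^3\times\R^3)}\,dt\le\frac C{\log T}.
\]
\end{corollary}

The exponent $\kappa$ can be computed from the proof, but it is small. For the Landau equation there is a much better exponent on bounded sets of velocities.

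\begin{theorem}\label{MT2}
Let $f$ be a renormalized solution of the Landau equation with bound $E_0$. For all $R,T\ge1$,
\[
\frac1T\int_0^T\inf_{M\in\cM}\|\beta(f(t))-\beta(M)\|^2_{L^2(\T^3\times B_R)}\,dt\le\frac{C(E_0,\gamma,R)}{\sqrt T}.
\]
\end{theorem}

These statements allow exceptional times and a Maxwellian which depends on $t$; see Section 7. Both features disappear for conservative solutions with slightly more integrability.

\begin{theorem}\label{MT3}
Let $f$ be as in Theorem \ref{MT1}. Suppose that its momentum and energy are conserved, that $t\mapsto\iint f\log f$ is nonincreasing, and that
\[
\sup_{t\ge0}\iint\big(f^p+f|v|^q\big)dx\,dv<\infty\qquad\text{for some }p>1,\ q>2.
\]
Let $M_\infty\in\cM$ have the same mass, momentum and energy as $f$. Then there is $\kappa'=\kappa'(p,q)>0$ such that
\[
\iint f(t)\log\frac{f(t)}{M_\infty}\,dx\,dv\le C(1+t)^{-\kappa'}\qquad\text{for all }t\ge0.
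\]
\end{theorem}

The decay in \cite{DV} is faster than any power of $t$. Theorem \ref{MT3} gives only one power, but it needs no derivative, no lower bound and no estimate which is uniform in $x$.

The main difficulty is that \eqref{super} is only an inequality, and that for these singular operators there is no splitting into gain and loss terms to integrate along characteristics. We show that the entropy dissipation bounds $\cR+\cP$ from below, so that $g$ is almost a supersolution of the free transport equation. The unknown defect measure then contributes a term which telescopes in time. Small dissipation forces $g$ to be regular in $v$, while free transport turns any dependence on $x$ into oscillations in $v$. Hence $g$ is almost independent of $x$.

Rates for these equations are known in several other regimes. For solutions near a Maxwellian, see Guo \cite{G}, Gressman--Strain \cite{GS} and Carrapatoso--Mischler \cite{CM}. Imbert and Silvestre \cite{IS} reduced the assumptions of \cite{DV}, for non-cutoff hard and moderately soft potentials, to pointwise bounds on the hydrodynamic quantities. In the spatially homogeneous case, Carrapatoso, Desvillettes and He \cite{CDH} treated the Landau--Coulomb equation, and Carlen, Carvalho and Lu \cite{CCL} proved time-averaged convergence for the Boltzmann equation with soft potentials. We know of no earlier rate for the inhomogeneous Landau or non-cutoff Boltzmann equation with general large data and no a priori assumption.

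Several of our tools are borrowed. The use of the Cauchy--Schwarz inequality against the entropy dissipation is as in Villani \cite{V2}. The recovery of $\nabla f$ by taking moments in $v_*$ is due to Desvillettes \cite{D1,D3}. The treatment of an error in divergence form by a weak $L^1$ estimate comes from Allard's constancy lemma \cite{Al}; see also \cite{DPR}. Section 4 is a one-sided version of the Fourier proof of velocity averaging \cite{GLPS,BD}.

The lower bound for the collision operators is proved in Section 2, and the stability of the equation $D(f)=0$ in Section 3. Section 4 contains the mixing estimate. Theorems \ref{MT1} and \ref{MT3} are proved in Section 5, and Theorem \ref{MT2} in Section 6. Section 7 describes what remains open.

\section{Entropy dissipation and the renormalized collision operators}

Unless otherwise stated, $C$ and $c$ are positive constants depending only on $E_0$ and the kernel, and $A$ is an absolute exponent. All three may change from line to line. Balls are centered at the origin. We write $\langle v\rangle^2=1+|v|^2$ and
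\[
e=\int f\,\langle v\rangle^2dv.
\]
In Sections 2.1 and 2.2, $f$ is a function of $v$ alone with finite mass, energy, entropy and dissipation. This is the case for $f(t,x,\cdot)$ at almost every $(t,x)$. In the Landau case such a function satisfies $\sqrt f\in H^1_{\rm loc}(\R^3)$, by a theorem of Desvillettes \cite{D3}.

\subsection{Estimates on the kernels}

In the Boltzmann case, let $\cB_n=\cB\,1_{\theta\ge1/n}$, and define $Q_n$, $\cR_n$, $\cP_n$ accordingly.

\begin{lemma}\label{kernel}
Let $R\ge1$ and $\phi\in C_c^2(B_R)$. Then
\begin{equation}\label{Rbound}
|\langle\cR,\phi\rangle|\le CR^Ae\,\|\phi\|_{C^2}.
\end{equation}
In the Boltzmann case, $\langle\cR_n,\phi\rangle\to\langle\cR,\phi\rangle$, and
\begin{equation}\label{square}
\iiint\cB\,f_*\,(\phi'-\phi)^2\le CR^Ae\,\|\phi\|_{C^1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
In the Landau case, $\bar a$, $\bar b$, $\bar c$ are convolutions of $f$ with kernels of size $|z|^{\gamma+2}$, $|z|^{\gamma+1}$, $|z|^\gamma$, except that $\bar c=-8\pi f$ when $\gamma=-3$. Hence
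\begin{equation}\label{abc}
\int_{B_R}(|\bar a|+|\bar b|+|\bar c|)\,dv\le CR^Ae,
\end{equation}
which gives \eqref{Rbound}.

In the Boltzmann case, the assumptions on $\gamma$ and $s$ give
\begin{equation}\label{weight}
\int_{B_{R+1}}|z|^\gamma\langle z\rangle^{2s}dv\le CR^A\langle v_*\rangle^2 .
\end{equation}
This controls the term containing $C_{\mathsf b}$. For the other terms we split the range of $\theta$.

If $\theta\le\langle z\rangle^{-1}$, then $|v'-v|\le1$, so only $v\in B_{R+1}$ contributes. The mean of $v'-v$ over a circle of constant $\theta$ is $-z\sin^2(\theta/2)$. Thus the mean of $\phi'-\phi$ is $O(\theta^2\langle z\rangle^2\|\phi\|_{C^2})$, while $(\phi'-\phi)^2\le\theta^2|z|^2\|\phi\|_{C^1}^2$. The integral of $\theta^2\mathsf b$ over this range is $O(\langle z\rangle^{2s-2})$, and \eqref{weight} applies.

If $\theta>\langle z\rangle^{-1}$, we estimate $\phi$ and $\phi'$ separately. The integral of $\mathsf b$ over this range is $O(\langle z\rangle^{2s})$, so \eqref{weight} controls the terms in $\phi$. For the terms in $\phi'$ we change variables from $v$ to $v'$, at fixed $v_*$ and $\sigma$, as in \cite{ADVW}. The Jacobian is at least $1/8$, we have $|z|/\sqrt2\le|v'-v_*|\le|z|$, and the angle between $v'-v_*$ and $\sigma$ is $\theta/2$. So \eqref{weight} applies again.

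These bounds are uniform in $n$, and the constants of the cancellation lemma for $\cB_n$ converge to $C_{\mathsf b}$. The convergence of $\cR_n$ follows by dominated convergence.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
Let $R\ge1$, $0\le\phi\in C_c^2(B_R)$, and suppose that $\cP\in L^1(B_R)$. Then
\[
\langle\cR+\cP,\phi\rangle\ge-C\|\phi\|_{C^1}\sqrt{D(f)}\,\Big(R^Ae+\int_{B_R}\cP\,dv\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $\psi=\phi\,(1+f)^{-2}$.

\emph{The Landau case.} Since $\sqrt f\in H^1_{\rm loc}$, we have $f\in L^3_{\rm loc}$, $\bar a\in L^\infty_{\rm loc}$, $\bar b\in L^2_{\rm loc}$ and $g\in H^1_{\rm loc}\cap L^\infty$. We integrate by parts, using $f\nabla(1+f)^{-2}=-\nabla g^2$ and $f(1+f)^{-2}=g-g^2$. This gives
\[
\langle\cR+\cP,\phi\rangle=-\int(\bar a\nabla f-\bar bf)\cdot\nabla\psi
=-\iint a(z)(f_*\nabla f-f\nabla_*f_*)\cdot\nabla\psi .
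\]
By the Cauchy--Schwarz inequality, its square is at most $2D(f)\int f\,\bar a\nabla\psi\cdot\nabla\psi$. Since $f\le(1+f)^4$ and $2f\le(1+f)^3$,
\[
f\,\bar a\nabla\psi\cdot\nabla\psi\le2|\bar a||\nabla\phi|^2+2\phi^2\cP .
\]
We conclude by \eqref{abc}.

\emph{The Boltzmann case.} Let $F=ff_*$ and $F'=f'f'_*$. The identity
\[
\frac{F'-F}{(1+f)^2}=(f_*'g'-f_*g)-g^2(f_*'-f_*)+f_*'\frac{(f'-f)^2}{(1+f)^2(1+f')}
\]
shows that $\langle\cR_n+\cP_n,\phi\rangle=\iiint\cB_n(F'-F)\psi$, and that this integral converges absolutely. We exchange pre- and post-collisional variables and discard the positive part:
\[
\iiint\cB_n(F'-F)\psi=\frac12\iiint\cB_n(F'-F)(\psi-\psi')
\ge-\iiint\cB\,(F-F')_+(\psi-\psi')_+ .
\]
Now $(F-F')_+\le2\sqrt F\,|\sqrt F-\sqrt{F'}|$ and $\iiint\cB(\sqrt F-\sqrt{F'})^2\le D(f)$. Letting $n\to\infty$, by Lemma \ref{kernel} and monotone convergence we get
\[
\langle\cR+\cP,\phi\rangle\ge-2\sqrt{D(f)}\,\Big(\iiint\cB\,F\,(\psi-\psi')_+^2\Big)^{1/2}.
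\]
Moreover,
\[
(\psi-\psi')_+\le\frac{|\phi-\phi'|}{(1+f)^2}+\phi'\,\frac{2(f'-f)_+}{(1+f)^2(1+f')},
\]
and therefore
\[
F(\psi-\psi')_+^2\le2f_*(\phi-\phi')^2+8(\phi')^2f_*\frac{(f'-f)^2}{(1+f)(1+f')^2}.
\]
The first term is controlled by \eqref{square}. After the same exchange of variables, the integral of the second against $\cB$ is $8\int\phi^2\cP\,dv$.
\end{proof}

\subsection{The inequality along the free flow}

We return to a renormalized solution $f(t,x,v)$. A \emph{Lebesgue time} is a Lebesgue point of the map $t\mapsto g(t)\in L^1(\T^3\times\R^3)$.

\begin{corollary}\label{free}
For each $R\ge1$ there is a function $\omega(t)\ge0$ with
\begin{equation}\label{omega}
\int_0^T\omega\,dt\le CR^A\sqrt T\qquad(T\ge1)
\end{equation}
and with the following property. Let $\phi\ge0$ be a smooth solution of $\partial_t\phi+v\cdot\nabla_x\phi=0$ whose support in $v$ is a compact subset of $B_{2R}$. Then, for all Lebesgue times $t_1<t_2$,
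\[
\iint g(t_1)\phi(t_1)\le\iint g(t_2)\phi(t_2)+\int_{t_1}^{t_2}\omega(t)\sup_x\|\phi(t,x,\cdot)\|_{C^1}\,dt .
\]
\end{corollary}

\begin{proof}
Test \eqref{super} with a cutoff function of $v$ equal to $1$ on $B_{2R}$. By \eqref{Rbound} and $\iint g\le1$, we get $\int_0^T\!\int_{\T^3}\!\int_{B_{2R}}\cP\le CR^AT$ for $T\ge1$. Set
\[
\omega(t)=C\int_{\T^3}\sqrt{D(f)}\,\Big(R^Ae+\int_{B_{2R}}\cP\,dv\Big)^{1/2}dx .
\]
Then \eqref{omega} follows from the Cauchy--Schwarz inequality. The last assertion follows from \eqref{super} and Proposition \ref{lower}.
\end{proof}

\section{The stability theorem for the entropy dissipation}

In this section $f$ is again a function of $v$ alone. We show that it is close to a Maxwellian when $D(f)$ is small. The local mass and energy of a renormalized solution are only integrable in $x$, so the constant has to depend polynomially on them.

For a polynomial $q$, let $[q]$ be the largest modulus of its coefficients. We use the Remez inequality \cite{BG} in the following form: if $q\neq0$ has degree at most two in at most six variables, then
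\begin{equation}\label{remez}
\big|\{|q|\le\lambda[q]\}\cap B_\Lambda\big|\le C\sqrt\lambda\,|B_\Lambda|\qquad(\Lambda\ge1,\ \lambda>0).
\end{equation}
We denote by $\cL$ the space of polynomials $\ell(v)=-\frac\alpha2|v|^2+\xi\cdot v+\ell_0$, with $\alpha,\ell_0\in\R$ and $\xi\in\R^3$.

\begin{theorem}\label{stab}
Let $\Lambda\ge2$. Suppose that $e\le\Lambda$ and $\int_{B_\Lambda}\beta(f)\,dv\ge1/\Lambda$. Then, for either collision operator, there is $M\in\cM$ such that
\[
\int_{B_\Lambda}|\beta(f)-\beta(M)|\,dv\le C\Lambda^AD(f)^{1/8}.
\]
\end{theorem}

\begin{proof}
In this proof $X\lesssim Y$ means $X\le C\Lambda^AY$. Let $\eta=\sqrt{D(f)}$. We may assume that $\eta$ is smaller than any prescribed quantity $(C\Lambda^A)^{-1}$, since otherwise $M=0$ will do. Let $r=3\Lambda^2$, and take $\chi\in C_c^\infty(B_{2r})$ with $0\le\chi\le1$, $\chi=1$ on $B_r$ and $|\nabla\chi|\le2/r$. Put $\Omega=B_{2r}\times B_{2r}$ and $F=ff_*$.

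We call a distribution on $B_{2r}$ or on $\Omega$ \emph{small} if it has the form $\operatorname{div}\cE+S$ with $\|\cE\|_{L^1}+\|S\|_{L^1}\lesssim\eta$. Smallness is preserved by multiplication by a function whose $C^1$ norm is $\lesssim1$. It is also preserved by integration in $v_*$ against such a function with compact support, and by the tensor product with $f$.

\emph{Step 1: the rotation fields.} For $i\ne j$, consider the divergence-free vector fields
\[
L_{ij}=z_i(\partial_j-\partial_{*j})-z_j(\partial_i-\partial_{*i})
\]
on $\R^6$. We claim that $L_{ij}F$ is small. In the Landau case, $L_{ij}F=2\sqrt F\,L_{ij}\sqrt F$ has norm $\lesssim\eta$ in $L^1(\Omega)$, by the definition of $D$.

In the Boltzmann case, let $\bar F$ be the mean of $F'$ over $\sigma\in S^2$. It depends only on $v+v_*$ and $|z|$, so $L_{ij}\bar F=0$. Since $F'$ is even in $\sigma$, $\bar F$ is also the mean over $\{\theta\le\pi/2\}$, where $\mathsf b\ge c$. Hence
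\[
\int_\Omega|z||F-\bar F|\le C\eta\,\Big(\iint_{|z|\le4r}|z|^{2-\gamma}F\Big)^{1/2}\lesssim\eta .
\]
The coefficients of $L_{ij}$ are $O(|z|)$, so $L_{ij}F=L_{ij}(F-\bar F)$ is small.

\emph{Step 2: a first order system for $f$.} The function $\chi f$ dominates $\beta(f)1_{B_\Lambda}$, which is bounded by $1$ and has mass at least $1/\Lambda$. By \eqref{remez},
\begin{equation}\label{gram}
[q]^2\lesssim\int\chi f\,q^2dv,\qquad [q]^2\lesssim\iint\chi\chi_*F\,q^2dv\,dv_*
\end{equation}
for polynomials of degree at most two in $v$ and in $(v,v_*)$ respectively. By inverting the Gram matrix of $1,v_1,v_2,v_3$, we find affine functions $q_j$ with $[q_j]\lesssim1$ such that $\psi_j=\chi q_j$ satisfies
\[
\int f\psi_j\,dv=0,\qquad\int f\psi_jv_i\,dv=\delta_{ij}.
\]
For $i\ne j$, an integration by parts in $v_*$ gives
\[
\int L_{ij}F\;\psi_j(v_*)\,dv_*=\partial_if+f\int f_*\big(z_i\partial_j\psi_j(v_*)-z_j\partial_i\psi_j(v_*)\big)dv_* .
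\]
The last integral is an affine function of $v$. Thus $\nabla f-(Wv+\xi)f$ is small, for a matrix $W$ and a vector $\xi$ with $|W|+|\xi|\lesssim1$.

\emph{Step 3: isotropy.} By Step 2, $z\times(\nabla-\nabla_*)F-(z\times Wz)F$ is small. By Step 1, so is $(z\times Wz)F$. Write $W=-\alpha I+W_0$ with $\operatorname{tr}W_0=0$. The polynomial $z\times Wz=z\times W_0z$ vanishes identically only if $W_0=0$. Testing against $\chi\chi_*\,z\times W_0z$ and using \eqref{gram}, we find $|W_0|^2\lesssim|W_0|\eta$. Therefore
\begin{equation}\label{system}
\nabla f-f\nabla\ell=\operatorname{div}\cE+S\quad\text{on }B_{2r},\qquad\|\cE\|_{L^1}+\|S\|_{L^1}\lesssim\eta,
\end{equation}
where $\ell=-\frac\alpha2|v|^2+\xi\cdot v$ and $[\ell]\lesssim1$.

Let $\bar v$ be the barycenter of $\chi f$, so that $|\bar v|\le\Lambda^2$. Testing \eqref{system} against $\chi(v)(v-\bar v)$ gives
\[
\alpha\int\chi f|v-\bar v|^2\ge3\int\chi f-6\int_{|v|\ge r}f-C\Lambda^A\eta
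\ge\frac2\Lambda-C\Lambda^A\eta>0 .
\]
So $\alpha>0$ and $e^\ell\in\cM$. If $\eta=0$, then \eqref{system} already proves the theorem. We assume $\eta>0$ from now on.

\emph{Step 4: the mollified function.} Let $\varphi$ be a smooth radial probability density supported in $\{1/2<|v|<1\}$. Put $h=\sqrt\eta$, $\varphi_h=h^{-3}\varphi(\cdot/h)$ and $f_h=f*\varphi_h$. By \eqref{system},
\[
\|\nabla f_h-f_h\nabla\ell\|_{L^1(B_\Lambda)}\lesssim h+\eta/h\lesssim\sqrt\eta .
\]
A log-concave weight on a convex body satisfies the $L^1$ Poincar\'e inequality, with a constant bounded by an absolute multiple of the diameter \cite{KLS}. Thus, if $\bar w$ is a median of $w$ for the measure $e^\ell dv$ on $B_\Lambda$, then
\[
\int_{B_\Lambda}|w-\bar w|\,e^\ell dv\le C\Lambda\int_{B_\Lambda}|\nabla w|\,e^\ell dv .
\]
With $w=f_he^{-\ell}$ and $M=\bar we^\ell$, we get $\|f_h-M\|_{L^1(B_\Lambda)}\lesssim\sqrt\eta$.

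\emph{Step 5: removal of the mollifier.} We have $\delta_0-\varphi_h=\operatorname{div}k_h$, where
\[
k_h(v)=\frac v{4\pi|v|^3}\int_{|w|>|v|/h}\varphi(w)\,dw .
\]
This kernel is supported in $B_h$, and $\|k_h\|_{L^1}\le h$. Convolution with $\nabla k_h$ is a Calder\'on--Zygmund operator. It is therefore of weak type $(1,1)$, with a norm which by scaling does not depend on $h$. On $B_\Lambda$, \eqref{system} gives
\[
f-f_h=k_h*(f\nabla\ell+S)+\nabla k_h*\cE .
\]
The first term on the right has $L^1$ norm $\lesssim\sqrt\eta$. The second is an integrable function on $B_\Lambda$, because the other two terms are. The weak type bound passes to it from its mollifications. Together with Step 4, this yields
\[
\big|\{v\in B_\Lambda:|f-M|>\lambda\}\big|\lesssim\sqrt\eta/\lambda\qquad(\lambda>0).
\]
Since $|\beta(f)-\beta(M)|\le\min\{1,|f-M|\}$, the choice $\lambda=\eta^{1/4}$ proves the theorem.
\end{proof}

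\section{The mixing estimate for renormalized solutions}

Let $R\ge1$. From now on $\chi\in C_c^\infty(B_{2R})$ satisfies $0\le\chi\le1$, $\chi=1$ on $B_R$ and $|\nabla\chi|\le2/R$. We put
\[
u=\chi g,\qquad\tilde u=u-\int_{\T^3}u\,dx .
\]
Then $0\le u\le1$ and $\|\tilde u(t)\|_2^2\le\|u(t)\|_2^2\le1$, where $\|\cdot\|_2$ is the norm of $L^2(\T^3\times\R^3)$. We use the characters $e^{2\pi i(k\cdot x+\zeta\cdot v)}$, with $k\in\mathbb Z^3$ and $\zeta\in\R^3$. The superscript ``$>K$'' denotes the Fourier projection onto $\{|\zeta|\ge K\}$.

The next proposition bounds the dependence on $x$ by the high frequencies in $v$.

\begin{proposition}\label{mix}
For all $R,K,T\ge1$,
\[
\int_0^T\|\tilde u\|_2^2\,dt\le C\int_0^{T+6K}\|\tilde u^{>K}\|_2^2\,dt+CK^2R^A\sqrt{T+6K}.
\]
\end{proposition}

\begin{proof}
Let $m$ be a smooth, radial, nonincreasing function on $\R^3$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. For $j\ge0$ put $m_j(k)=m(2^{-j}k)-m(2^{1-j}k)$. Then $m_j\ge0$, and $\sum_jm_j(k)=1_{k\ne0}$ on $\mathbb Z^3$. Let $\Pi_j$ be the Fourier projection onto $\{2^{j-1}\le|k|\le2^{j+1}\}$. Each $k$ lies in at most three of these sets.

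Fix $t$, and let $\phi_j$ be the image of $u(t)$ under the Fourier multiplier $m_j(k)m(\zeta/K)$. By Plancherel's theorem,
\begin{equation}\label{planch}
\|\tilde u(t)\|_2^2\le\sum_{j\ge0}\langle u(t),\phi_j\rangle+\|\tilde u^{>K}(t)\|_2^2 .
\end{equation}
The kernels of these multipliers are uniformly bounded in $L^1$. Since $0\le u\le1$, there is an absolute constant $C_0$ such that
\[
|\phi_j|\le C_0,\qquad|\nabla_v\phi_j|\le C_0K,\qquad|\nabla_x\phi_j|\le C_02^j .
\]
Set $\phi_j^\tau(x,v)=\phi_j(x-\tau v,v)$ and $\tau_j=6K2^{-j}$. For $0\le\tau\le\tau_j$, the function $\chi\,(C_0+\phi_j^\tau)$ is a nonnegative solution of the free transport equation. Its $C^1$ norm in $v$ is at most $CK$. For almost every $t$, all the times $t$ and $t+\tau_j$ are Lebesgue times. With $N(t)=\iint u(t)\in[0,1]$, Corollary \ref{free} gives
\begin{equation}\label{step}
\langle u(t),\phi_j\rangle\le\langle u(t+\tau_j),\phi_j^{\tau_j}\rangle+C_0\big(N(t+\tau_j)-N(t)\big)+CK\int_t^{t+\tau_j}\omega .
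\end{equation}

The velocity frequencies of $\phi_j^{\tau_j}$ have the form $\zeta-\tau_jk$, with $|\zeta|\le2K$ and $|k|\ge2^{j-1}$. Their modulus is at least $K$. Since $\|\phi_j^{\tau_j}\|_2\le\|\Pi_j\tilde u(t)\|_2$,
\[
\langle u(t+\tau_j),\phi_j^{\tau_j}\rangle\le\frac16\|\Pi_j\tilde u(t)\|_2^2+\frac32\|\Pi_j\tilde u^{>K}(t+\tau_j)\|_2^2 .
\]
Now integrate \eqref{step} over $t\in[0,T]$. The middle term telescopes, and its integral is at most $C_0\tau_j$. By \eqref{omega}, the integral of the last term is at most $CK\tau_jR^A\sqrt{T+6K}$. We sum over $j$, using $\sum_j\tau_j=12K$ and \eqref{planch}:
\[
\int_0^T\|\tilde u\|_2^2\le\frac12\int_0^T\|\tilde u\|_2^2+\frac{11}2\int_0^{T+6K}\|\tilde u^{>K}\|_2^2+CK^2R^A\sqrt{T+6K}.
\]
The first term on the right is absorbed by the left side.
\end{proof}

\section{Convergence to the global Maxwellians}

\subsection{Non-degeneracy of the Maxwellians}

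By \eqref{bounds}, at least half of the mass of $f(t)$ lies in $\{|v|<R_0,\ f\le R_0\}$, for some $R_0=R_0(E_0)\ge1$. Since $g(1-g)=f/(1+f)^2$, there is $c_0=c_0(E_0)>0$ with
\begin{equation}\label{nondeg}
\int_{\T^3}\int_{B_{R_0}}g(1-g)\,dv\,dx\ge c_0\qquad\text{for almost every }t .
\end{equation}

\begin{lemma}\label{param}
For each $C_1>0$ there are $R_1\ge R_0$ and $C_2$, depending only on $C_1$ and $E_0$, with the following property. Suppose that $M=e^\ell$, with $\ell\in\cL$, satisfies
\[
\int_{B_{R_0}}\beta(M)(1-\beta(M))\,dv\ge\frac{c_0}4,\qquad\int_{B_{R_1}}\beta(M)\,dv\le C_1 .
\]
Then $[\ell]\le C_2$ and $\alpha\ge R_1^{-2}$. In particular $M\in\cM$.
\end{lemma}

\begin{proof}
The first integrand is at most $e^{-|\ell|}$. So $|\ell|\le C$ on a subset of $B_{R_0}$ of measure at least $c_0/8$, and \eqref{remez} bounds $[\ell]$. If $\alpha<R_1^{-2}$, then
\[
M(v)M(-v)=e^{2\ell_0-\alpha|v|^2}\ge c\qquad\text{on }B_{R_1}.
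\]
Then $\beta(M)\ge c$ on half of $B_{R_1}$. For large $R_1$ this contradicts the second assumption.
\end{proof}

\subsection{Proof of Theorem \ref{MT1} and Corollary \ref{Cor}}

Put
\[
R=T^\kappa,\qquad K=R^{15},\qquad\Lambda=R^{16},
\]
where $\kappa\le1/30$ will be chosen below. We may assume that $T$ is large, since for bounded $T$ we can take $Z_T=[0,T]$. In particular $6K\le T$ and $2R\le\Lambda$. Define
\[
\delta(t,x)=\inf_{M\in\cM}\int_{B_{2R}}|g(t,x,v)-\beta(M(v))|\,dv .
\]
If $e(t,x)>\Lambda$, then $\delta\le CR^3\le CR^3e/\Lambda$. If $\int_{B_{2R}}g<1/\Lambda$, then $\delta\le1/\Lambda$. In the remaining case Theorem \ref{stab} applies. By \eqref{bounds}, the bound on the total dissipation and Jensen's inequality,
\begin{equation}\label{delta}
\frac1T\int_0^{2T}\!\!\int_{\T^3}\delta\,dx\,dt\le\frac{CR^3}\Lambda+C\Lambda^AT^{-1/8}.
\end{equation}

The superlevel sets of a Maxwellian are balls. By the coarea formula, the total variation of $\chi\beta(M)$ is at most $CR^2$ for every $M\in\cM$. Since $0\le u\le1$, at each $(t,x)$ we have
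\begin{equation}\label{high}
\|u^{>K}\|_{L^2_v}^2\le C\sup_{|h|\le1/K}\|u(\cdot+h)-u\|_{L^1_v}\le C\Big(\frac{R^2}K+\delta\Big).
\end{equation}
Choose the absolute constant $\kappa$ so small that
\[
\Lambda^AT^{-1/8}\le R^{-13},\qquad K^2R^AT^{-1/2}\le R^{-13}.
\]
Since $\|\tilde u^{>K}\|_2\le\|u^{>K}\|_2$, Proposition \ref{mix}, \eqref{delta} and \eqref{high} give
\begin{equation}\label{homog}
\frac1T\int_0^T\|\tilde u\|_2^2\,dt\le CR^{-13}.
\end{equation}

Let $\varepsilon(t)=\inf_{M\in\cM}\|g(t)-\beta(M)\|_{L^1(\T^3\times B_R)}$. For almost every $y\in\T^3$, the triangle inequality gives
\[
\varepsilon(t)\le\int_{\T^3}\|u(t,x)-u(t,y)\|_{L^1_v}\,dx+\delta(t,y).
\]
We average over $y$, and obtain $\varepsilon(t)\le CR^{3/2}\|\tilde u(t)\|_2+\int\delta(t,y)\,dy$. By \eqref{delta} and \eqref{homog}, the mean of $\varepsilon$ over $[0,T]$ is at most $CR^{-5}$. Let $Z_T$ be the set of times at which $\varepsilon(t)\ge R^{-4}$ or \eqref{bounds} fails. Then $|Z_T|\le CT/R$.

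For $t\notin Z_T$, take $M_t\in\cM$ with $\|g(t)-\beta(M_t)\|_{L^1(\T^3\times B_R)}\le R^{-4}$. By \eqref{nondeg}, Lemma \ref{param} applies with $C_1=2$. This gives the bounds on the parameters, and $M_t\le Ce^{-c|v|^2}\le R$. Now $\min\{f,R\}$ is a $(1+R)^2$-Lipschitz function of $\beta(f)$. Hence
\[
\|\min\{f(t),R\}-M_t\|_{L^1}\le(1+R)^2R^{-4}+\iint_{|v|\ge R}(f+M_t)\le CR^{-2}.
\]
This proves Theorem \ref{MT1}.

For the corollary, note that $\iint(f-R)_+\le E_0/\log R$ by \eqref{bounds}. On $Z_T$ we use the trivial bound $\inf_M\|f-M\|_{L^1}\le1$. \qed

\subsection{Proof of Theorem \ref{MT3}}

Here $\nu$ denotes positive exponents depending only on $p$ and $q$. Let $T$ be large, and choose $t\in[0,T]\setminus Z_T$. The $L^p$ bound gives $\iint(f-T^\kappa)_+\le CT^{-\kappa(p-1)}$, so $\|f(t)-M_t\|_{L^1}\le CT^{-\nu}$. By interpolation with the moment of order $q$,
\[
\iint|f(t)-M_t|\,\langle v\rangle^2\le CT^{-\nu}.
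\]
The mass, momentum and energy of $M_t$ are therefore within $CT^{-\nu}$ of those of $M_\infty$. So the same estimate holds with $M_\infty$ in place of $M_t$.

Since $\lambda\log\lambda-\lambda+1\le|\lambda-1|(1+\log^+\lambda)$ for $\lambda\ge0$,
\[
\iint f\log\frac f{M_\infty}\le C\iint|f-M_\infty|\big(\langle v\rangle^2+\log^+f\big)\le CT^{-\nu}
\]
at time $t$. For the term in $\log^+f$ we used the Cauchy--Schwarz inequality and the $L^p$ bound. The relative entropy is nonincreasing, so the same bound holds at time $T$. \qed

\section{The case of the Landau equation}

For the Landau operator we can dispense with the upper bound on $e$ in Section 3. This allows us to absorb the high frequencies in Proposition \ref{mix} with a fixed value of $K$. In this section $R\ge R_0$ is fixed, constants may depend on $R$, and we write $B=B_{2R}$ and $w=g(1-g)$.

\subsection{A linear stability estimate}

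In the next two lemmas, $f$, $f_1$, $f_2$ are functions of $v$ whose square roots belong to $H^1_{\rm loc}$.

\begin{lemma}\label{lin}
Let $m>0$, and suppose that $D(f)\le1$.
\begin{enumerate}
\item[(i)] If $\int_Bg\ge m$, then $\int_B|\nabla g|\le C_m$.
\item[(ii)] If $\int_Bw\ge m$, then there is $\ell\in\cL$ with $[\ell]\le C_m$ and
\[
\|g-\beta(e^\ell)\|_{L^2(B)}^2\le C_mD(f).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the measure $\mu=g1_B\,dv$ has density at most $1$ and mass at least $m$. The field $X=\nabla\log f$ belongs to $L^2(\mu)$, and
\begin{equation}\label{korn}
\iint|z\times(X-X_*)|^2d\mu\,d\mu_*\le CD(f).
\end{equation}
By \eqref{remez}, there are affine functions $q_j$ with $[q_j]\le C_m$, $\int q_j\,d\mu=0$ and $\int q_jv_i\,d\mu=\delta_{ij}$. For $i\ne j$, the integral
\[
\int\big(z_i(X_j-X_{*j})-z_j(X_i-X_{*i})\big)\,q_j(v_*)\,d\mu(v_*)
\]
equals $X_i(v)$ plus an affine function of $v$. Hence $X$ is within $C_m\sqrt{D(f)}$ of an affine field $Wv+\xi$ in $L^2(\mu)$. We insert this in \eqref{korn} and use \eqref{remez} again. It follows that the trace-free part of $W$ is at most $C_m\sqrt{D(f)}$. So there is $\ell\in\cL$ with $\ell(0)=0$ and
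\begin{equation}\label{fisher}
\int_Bg\,|X-\nabla\ell|^2dv\le C_mD(f).
\end{equation}

(i) Let $n=\nabla\ell/|\nabla\ell|$, or $n=0$ if $\ell=0$. This is a constant field or a radial unit field about some point, so $\int_B|\operatorname{div}n|\le C$. Since $\nabla g=wX$,
\[
|\nabla g|\le\nabla g\cdot n+2w|X-\nabla\ell| .
\]
Integrate over $B$, integrate the first term by parts, and use $0\le w\le g\le1$ and \eqref{fisher}.

(ii) By (i) and \eqref{fisher}, $\int_Bw|\nabla\ell|\le C_m$. So $[\ell]\le C_m$ by \eqref{remez}. Put $G=\beta(fe^{-\ell})$. On $B$, the function $G(1-G)$ is comparable to $w$, and $\nabla G=G(1-G)(X-\nabla\ell)$. If $\bar G$ is the mean of $G$ over $B$, the Poincar\'e inequality and \eqref{fisher} give
\[
\|G-\bar G\|_{L^2(B)}^2\le C_mD(f).
\]
By Jensen's inequality, $\bar G(1-\bar G)\ge1/C_m$. Thus $\bar G=\beta(e^{\ell_0})$ with $|\ell_0|\le C_m$. Finally, $g=e^\ell G/(1-G+e^\ell G)$ is a $C_m$-Lipschitz function of $G\in[0,1]$, uniformly for $v\in B$. So (ii) holds with $\ell+\ell_0$ in place of $\ell$.
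\end{proof}

\begin{lemma}\label{rel}
For each $\tau>0$ there are $K\ge1$ and $C_\tau$ with the following property. If $\int_{B_R}w_2\ge c_0/2$, then $U=\chi\,(g_1-g_2)$ satisfies
\[
\|U^{>K}\|_{L^2}^2\le\tau\|U\|_{L^2}^2+C_\tau\big(D(f_1)+D(f_2)\big).
\]
\end{lemma}

\begin{proof}
Since $\|U\|_{L^2}\le C$, we may assume that $D(f_1),D(f_2)\le1$.

Suppose first that $\int_{B_R}w_1\ge c_0/4$. Take $\ell_1,\ell_2$ from Lemma \ref{lin}(ii), and put $U_0=\chi\,(\beta(e^{\ell_1})-\beta(e^{\ell_2}))$. As $[\ell_1]$ and $[\ell_2]$ are bounded,
\[
\|U_0\|_{H^1}\le C[\ell_1-\ell_2]\le C\|U_0\|_{L^2}.
\]
Thus $\|U_0^{>K}\|_{L^2}\le CK^{-1}\|U_0\|_{L^2}$. Since $\|U-U_0\|_{L^2}^2\le C(D(f_1)+D(f_2))$, the claim holds for large $K$.

Suppose now that $\int_{B_R}w_1<c_0/4$. Then $\|U\|_{L^2}\ge c$, because $|w_1-w_2|\le|g_1-g_2|$. Let $m>0$. For each $i$, either $\|\chi g_i\|_{L^2}^2\le\int_Bg_i<m$, or $\chi g_i$ has total variation at most $C_m$ by Lemma \ref{lin}(i). By the first inequality in \eqref{high},
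\[
\|U^{>K}\|_{L^2}^2\le4m+C_m/K .
\]
This is at most $\tau c^2$ if we take $m$ small and then $K$ large.
\end{proof}

\subsection{Proof of Theorem \ref{MT2}}

By \eqref{nondeg} and \eqref{bounds}, there are $c_1$ and $C_1$, depending only on $E_0$, such that for almost every $t$ the set
\[
Y_t=\Big\{y\in\T^3:\ \int_{B_{R_0}}w(t,y,v)\,dv\ge\frac{c_0}2,\quad e(t,y)\le C_1-1\Big\}
\]
has measure at least $c_1$. We may assume that $R\ge R_1$, where $R_1$ is given by Lemma \ref{param} for this $C_1$. Put $\mathcal D(t)=\int_{\T^3}D(f)\,dx$.

The mean over $x$ minimizes the mean square deviation. Hence, for each $y$,
\[
\|\tilde u^{>K}(t)\|_2^2\le\int_{\T^3}\|(u(t,x)-u(t,y))^{>K}\|_{L^2_v}^2\,dx .
\]
We apply Lemma \ref{rel} and average over $y\in Y_t$. Since
\begin{equation}\label{var}
\int_{\T^3}\int_{\T^3}\|u(t,x)-u(t,y)\|_{L^2_v}^2\,dx\,dy=2\|\tilde u(t)\|_2^2,
\end{equation}
we obtain
\[
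\|\tilde u^{>K}(t)\|_2^2\le\frac{2\tau}{c_1}\|\tilde u(t)\|_2^2+C_\tau\mathcal D(t).
\]
Insert this in Proposition \ref{mix}, and fix $\tau$ so small that the first term can be absorbed. This fixes $K$. The interval $[T,T+6K]$ contributes only a constant, because $\|\tilde u\|_2\le1$. Therefore
\begin{equation}\label{sqrtT}
\int_0^T\|\tilde u\|_2^2\,dt\le C\sqrt T .
\end{equation}

For almost every $y\in Y_t$ there is $M\in\cM$ with
\[
\|g(t,y)-\beta(M)\|_{L^2(B)}^2\le CD(f(t,y)).
\]
Indeed, if $D(f(t,y))$ is below a small constant, this follows from Lemma \ref{lin}(ii) and Lemma \ref{param}. Otherwise we take $M=0$. The triangle inequality, an average over $Y_t$ and \eqref{var} now give
\[
\inf_{M\in\cM}\|g(t)-\beta(M)\|_{L^2(\T^3\times B_R)}^2\le C\|\tilde u(t)\|_2^2+C\mathcal D(t).
\]
We integrate in time and use \eqref{sqrtT}. \qed

\section{Further remarks}

We close with the limitations of these results.

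\begin{remark}\rm
Under \eqref{bounds} alone, one cannot expect a rate of convergence to the Maxwellian which has the initial energy. Even for the spatially homogeneous Boltzmann equation with soft potentials, this convergence can be arbitrarily slow when the datum has long energy tails \cite{CCL}. This is why $M_t$ depends on $t$ in Theorem \ref{MT1}. We do not prove that its temperature has a limit. We also do not know whether the exceptional set $Z_T$ can be removed without the assumptions of Theorem \ref{MT3}.
\end{remark}

\begin{remark}\rm
The logarithm in Corollary \ref{Cor} comes only from the mass carried by $\{f>T^\kappa\}$. The lower bound on $f$ holds with an algebraic error, since \eqref{main} implies $\|(M_t-f(t))_+\|_{L^1}\le CT^{-\kappa}$. We do not claim that the logarithm, or the exponent in Theorem \ref{MT2}, is optimal.
\end{remark}

\begin{remark}\rm
Sections 2.1, 2.2, 3 and 6.1 concern functions of $v$ alone. The geometry of the torus and the absence of a force field enter through Proposition \ref{mix}. Bounded domains and the Vlasov--Poisson--Landau system would require a substitute for that proposition, and they are not covered here.
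\end{remark}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, Entropy dissipation and long-range interactions, Arch. Ration. Mech. Anal. 152 (2000), 327--355.

\bibitem{AV1} R. Alexandre, C. Villani, On the Boltzmann equation for long-range interactions, Comm. Pure Appl. Math. 55 (2002), 30--70.

\bibitem{AV2} R. Alexandre, C. Villani, On the Landau approximation in plasma physics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 61--95.

\bibitem{Al} W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, Proc. Sympos. Pure Math. 44 (1986), 1--28.

\bibitem{BD} F. Bouchut, L. Desvillettes, Averaging lemmas without time Fourier transform and application to discretized kinetic equations, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 19--36.

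\bibitem{BG} Yu. A. Brudnyi, M. I. Ganzburg, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973), 345--356.

\bibitem{CCL} E. A. Carlen, M. C. Carvalho, X. Lu, On strong convergence to equilibrium for the Boltzmann equation with soft potentials, J. Stat. Phys. 135 (2009), 681--736.

\bibitem{CDH} K. Carrapatoso, L. Desvillettes, L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case, Arch. Ration. Mech. Anal. 224 (2017), 381--420.

\bibitem{CM} K. Carrapatoso, S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, Ann. PDE 3 (2017), Art. 1.

\bibitem{DPR} G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications, Ann. of Math. 184 (2016), 1017--1039.

\bibitem{D1} L. Desvillettes, Entropy dissipation rate and convergence in kinetic equations, Comm. Math. Phys. 123 (1989), 687--702.

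\bibitem{D2} L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, Arch. Ration. Mech. Anal. 110 (1990), 73--91.

\bibitem{D3} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, J. Funct. Anal. 269 (2015), 1359--1403.

\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005), 245--316.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989), 321--366.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988), 110--125.

\bibitem{GS} P. T. Gressman, R. M. Strain, Global classical solutions of the Boltzmann equation without angular cut-off, J. Amer. Math. Soc. 24 (2011), 771--847.

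\bibitem{G} Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002), 391--434.

\bibitem{IS} C. Imbert, L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, J. Amer. Math. Soc. 35 (2022), 625--703.

\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits, Isoperimetric problems for convex bodies and a localization lemma, Discrete Comput. Geom. 13 (1995), 541--559.

\bibitem{L1} P.-L. Lions, On Boltzmann and Landau equations,
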